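\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Wilton ripples at finite amplitude]{Periodic traveling water waves with vanishing surface tension: Wilton ripples at finite amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wilton ripples are usually studied as resonant bifurcations from flat water. We study them on Stokes waves of arbitrary amplitude, where they govern the limit of vanishing surface tension for the steady Euler equations on deep water. We prove that a nondegenerate Stokes wave persists, with the same speed and period, for every sufficiently small surface tension, resonant or not. We also prove that no smooth Stokes wave can be reached by a continuous path of symmetric capillary-gravity waves, as computations have suggested since the work of Schwartz and Vanden-Broeck and of Chen and Saffman. The obstruction is an exponentially small parasitic ripple. We show that it never vanishes and determine its exponent. It separates the nearby solutions into infinitely many families, each of which contains ripples of finite steepness when the Stokes wave is nondegenerate.
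\end{abstract}

\maketitle

\section{Introduction}

In \cite{AAS}, Akers, Ambrose, and Sulon studied periodic traveling hydroelastic waves at parameter values for which two Fourier modes of the flat state have the same speed. They constructed sheets of small solutions, and computed the Wilton ripples which arise when one wavenumber divides the other. There is one such resonance for each harmonic, and the resonant parameters accumulate where the stiffness of the surface vanishes. The same is true in Wilton's original problem of capillary-gravity waves on deep water \cite{Wilton}. The present work concerns this accumulation point, for Wilton's problem and with no restriction on the amplitude.

Surface tension is very small for an ocean wave, and the theory of Stokes waves sets it to zero. Two questions arise. Is a Stokes wave close to an exact traveling wave when the surface tension is small but positive? If so, can one pass continuously from the one to the other? Ambrose and Masmoudi justified the zero surface tension limit for the initial value problem on a fixed time interval \cite{AM}, but this gives no information on steady waves. The difficulty is that very short capillary waves can keep pace with a Stokes wave, and they resonate with it whenever a whole number of them fits into a period.

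These short waves are the parasitic ripples of Longuet-Higgins \cite{LH}; see also Crapper \cite{Crapper}. The computations of Schwartz and Vanden-Broeck \cite{SVB} and of Chen and Saffman \cite{CS} indicated that a gravity wave cannot be reached by continuation in the surface tension. Shelton, Milewski, and Trinh later computed a long sequence of branches, distinguished by the number of ripples \cite{SMT}. Shelton and Trinh explained this picture by formal exponential asymptotics \cite{ST}. To our knowledge, neither question has been answered rigorously.

We answer both. The answer to the first is yes for every nondegenerate Stokes wave, and so for all but a discrete set of the waves on the branch from flat water to the highest wave. No small value of the surface tension has to be excluded. The answer to the second, in the class of symmetric waves, is no for every smooth Stokes wave. We also prove that the branches of ripples exist, and we establish the exponential rate predicted in \cite{ST}.

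Rigorous existence results for small Wilton ripples go back to Reeder and Shinbrot \cite{RS} and Jones and Toland \cite{JT}. Recent work treats their instability \cite{HMPS} and certifies individual large waves by computer \cite{SWB}. None of these results is uniform as the order of the resonance tends to infinity. Exponentially small ripples have been studied rigorously for solitary waves of small amplitude \cite{Beale}, \cite{Sun}, \cite{Lombardi}, where the underlying wave is explicit to leading order. Here the Stokes wave is not explicit, and we use only its monotonicity.

Our proofs draw on several earlier ideas. Bernoulli's law was continued off the surface as an ordinary differential equation by Lewy \cite{Lewy}. The square root singularity above the crest of a Stokes wave was studied by Grant \cite{Grant}, Tanveer \cite{Tanveer}, and Plotnikov and Toland \cite{PT}. Rescaling near a complex singularity to detect an exponentially small effect is the method of Kruskal and Segur \cite{KS}, and the scaling for this problem appears formally in \cite{ST}. Integration of a slow-fast system along complex paths of decay is familiar from the work of Neishtadt \cite{Neishtadt}. The main new point is to attach an exactly invariant manifold to each wave. The distance from the wave to this manifold solves a scalar linear equation, even when the ripples are nonlinear, and its phase gives a topological invariant.

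Section \ref{sec:equations} contains the governing equations and the analytic continuation of the Stokes wave. The main theorems are stated in Section \ref{sec:main}. We prove existence by a Lyapunov--Schmidt reduction in Section \ref{sec:existence}, construct the invariant in Section \ref{sec:ripple}, and combine the two to obtain the branches in Section \ref{sec:branches}.

\section{Governing equations}\label{sec:equations}

We give the traveling wave problem in three forms: as Bernoulli's law, as an equation in a Sobolev space, and as a system of ordinary differential equations.

\subsection{Traveling waves}

Consider a two-dimensional, irrotational, incompressible fluid of unit density and infinite depth, with gravity $g>0$ and surface tension $\sigma\geq0$. In the frame of a wave of period $2\pi$ and speed $c$, the fluid is the image of the half-plane $\{w=\alpha+i\beta:\beta<0\}$ under a conformal map $z$, with $z(w)-w$ bounded and $2\pi$-periodic. The complex potential is $cw$. On $\beta=0$ we write
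\[
z'=e^{\tau+i\theta},\qquad A=1-2\lambda\Im z,\qquad
\lambda=\frac{g}{c^2},\qquad \eps=\frac{\sigma}{c^2}.
\]
Thus $\theta$ is the tangent angle, $e^{-\tau}\theta'$ is the curvature, and $ce^{-\tau}$ is the fluid speed. With a suitable origin on the vertical axis, Bernoulli's law is $e^{-2\tau}-2\eps e^{-\tau}\theta'=A$. Hence
\begin{equation}\label{eq:wave}
2\eps\theta'=e^{-\tau}-Ae^{\tau},\qquad A'=-2\lambda e^\tau\sin\theta .
\end{equation}

\begin{definition}
A \emph{wave} is a solution $(z,\lambda,\eps)$ of \eqref{eq:wave}, with $\lambda>0$ and $\eps\geq0$, such that $z$ is smooth and $z'\neq0$ on the closed lower half-plane, and $z(-\bar w)=-\overline{z(w)}$. A \emph{Stokes wave} is a wave with $\eps=0$ and $-\pi/2<\theta<0$ on $(0,\pi)$.
\end{definition}

All waves in this paper are therefore symmetric. We fix a Stokes wave, mark its quantities with the subscript $0$, and put
\[
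q=\sqrt{A_0}=e^{-\tau_0},\qquad \nu=\frac1\pi\int_0^\pi q\,d\alpha .
\]
A Stokes wave is real analytic \cite{Lewy}. A ripple riding on it will have local wavenumber $q/\eps$, so that about $\nu/\eps$ ripples fit into a period.

\subsection{Reformulation and mapping properties}

Let $H^k$ be the Sobolev space of $2\pi$-periodic functions, with norm $\|\cdot\|_k$, and write $\|\cdot\|=\|\cdot\|_0$. Let $H^k_e$ be the subspace of real, even functions. We denote the mean of $u$ by $[u]$ and the projection onto strictly negative frequencies by $\Pi_-$, and we set $\HH=2\Pi_-$. The operators $|\partial|$ and $\partial^{-1}$ have symbols $|k|$ and $1/(ik)$, and they annihilate constants.

We take $u=\tau+[A]$ as the unknown. It determines the wave through
\[
\tau+i\theta=\HH u,\qquad A=[u]-2\lambda\,\partial^{-1}\Im e^{\HH u}.
\]
Since $\theta'=-|\partial|u$, the problem \eqref{eq:wave} with $\lambda=\lambda_0$ becomes
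\begin{equation}\label{eq:F}
F(u,\eps):=\eps|\partial|u-\tfrac12\left(Ae^\tau-e^{-\tau}\right)=0 .
\end{equation}
The map $F(\cdot,0)$ is analytic from $H^k_e$ to itself for every $k\geq1$. It follows that $H^1_e$ solutions with $\eps>0$ are smooth.

The operator $L_0=D_uF(u_0,0)$ is the sum of multiplication by $-q$ and an operator of order $-1$. We call the Stokes wave \emph{nondegenerate} if $L_0$ is injective on smooth even functions. By the Fredholm alternative, $L_0$ is then an isomorphism of $H^k_e$ for every integer $k$.

\begin{remark}\label{rem:BDT}
Buffoni, Dancer, and Toland constructed a continuous path of Stokes waves which starts at flat water, along which $\min q\to0$, and on which the points where the linearization of Babenko's equation has an even kernel are isolated \cite{BDT}, \cite[Chapters 9--11]{BT}. Babenko's equation is obtained by applying a fixed linear operator to $Az'-1/\overline{z'}=-2e^{i\theta}F(u,0)$. Hence the waves on this path are nondegenerate in our sense, except at isolated points.
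\end{remark}

\subsection{A slow-fast system}

Given a wave, define $m(w)=\overline{z'(\bar w)}$. This function is holomorphic and has no zeros in the \emph{upper} half-plane. It tends to $1$ as $\beta\to\infty$, satisfies $m(-\bar w)=\overline{m(w)}$, and is positive on the lines $\alpha=0$ and $\alpha=\pi$. On the real axis $m=e^{\tau-i\theta}$. With $\Phi=e^{i\theta}$, the equations \eqref{eq:wave} read
\begin{equation}\label{eq:ode}
2i\eps\Phi'=Am\Phi^2-\frac1m,\qquad A'=i\lambda m\,(\Phi^2-1).
\end{equation}
We regard \eqref{eq:ode} as a holomorphic system in the upper half-plane with \emph{given} coefficient $m$. The wave itself is one solution along the real axis, and we will compare it with others. Written in terms of $\beta$, the system is real on the lines $\alpha=0$ and $\alpha=\pi$.

For the Stokes wave, \eqref{eq:ode} reduces to
\begin{equation}\label{eq:reduced}
\Phi_0=\frac1{m_0\sqrt{A_0}},\qquad
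A_0'=i\lambda_0\left(\frac1{A_0m_0}-m_0\right).
\end{equation}

\subsection{Continuation of the Stokes wave}

Let $S=\{0<\alpha<\pi,\ \beta>0\}$. The following lemma is close to results in \cite{Tanveer}, \cite{PT}; we include a short proof.

\begin{lemma}\label{lem:stokes}
There is $\beta_0>0$ such that $A_0$ extends holomorphically to a neighborhood of $\overline S\setminus\{i\beta:\beta\geq\beta_0\}$. On this set $A_0\neq0$ and $0\leq\arg A_0<\pi/2$. As $\beta\uparrow\beta_0$, the value $A_0(i\beta)$ decreases to zero. The inverse function extends holomorphically to $A=0$, with
\begin{equation}\label{eq:inverse}
w^0(A)=i\beta_0-\tfrac i2M_0A^2+O(A^3),\qquad M_0=\frac{m_0(i\beta_0)}{\lambda_0}>0 .
\end{equation}
For small $A$ with $0<\arg A\leq2\pi/5$, we have $w^0(A)\in S$ and $A_0(w^0(A))=A$.
\end{lemma}

\begin{proof}
We drop the subscripts. By the maximum principle, $0<\arg m<\pi/2$ in $S$. We continue $A$ along vertical lines by solving
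\[
\partial_\beta A=\lambda\left(m-\frac1{Am}\right).
\]
Let $0<\alpha<\pi$. While $0\leq\arg A\leq\pi/2$, the right side has positive imaginary part. At a point with $\arg A=\pi/2$ we would have
\[
\partial_\beta\arg A=\lambda\left(-\frac{\Re m}{|A|}+\frac{\Im(1/m)}{|A|^2}\right)<0 .
\]
Thus $A$ stays in the open first quadrant and $\Im A$ increases. In particular the solution exists for all $\beta>0$.

On the lines $\alpha=0$ and $\alpha=\pi$ the solution is real, and it extends holomorphically as long as it is positive. Since $\Im A>0$ in $S$, the Cauchy--Riemann equations give $\partial_\beta A\geq0$ on $\alpha=\pi$ and $\partial_\beta A\leq0$ on $\alpha=0$. So there is no zero on $\alpha=\pi$. On $(0,\pi)$ the function $\tau=-\frac12\log A$ is strictly decreasing with mean zero, and so $A(0)<1$. Because $m\to1$, it follows that $A(i\beta)$ reaches zero at a finite height $\beta_0$.

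The inverse function solves $dw/dA=-iAm/(\lambda(1-Am^2))$, which is regular at $(i\beta_0,0)$. This gives \eqref{eq:inverse}. Since $w^0$ is imaginary for real $A$, we have $\Re w^0(A)=\frac12M_0\Im A^2+O(|A|^2|\Im A|)$, which is positive in the stated sector. The identity $A_0(w^0(A))=A$ extends to the sector by analytic continuation.
\end{proof}

We extend $q=\sqrt{A_0}$ accordingly, so that $0\leq\arg q<\pi/4$, and define
\[
\chi=\int_0^{\beta_0}q(i\beta)\,d\beta>0 .
\]

\section{Main theorems}\label{sec:main}

\begin{theorem}[Existence]\label{thm:exist}
Let $(z_0,\lambda_0,0)$ be a nondegenerate Stokes wave. There are $\eps_0>0$, smooth periodic functions $z_1,z_2,\dots$, and for \emph{every} $\eps\in(0,\eps_0)$ a wave $(z^\eps,\lambda_0,\eps)$, such that for all $N$ and $k$,
\[
\Big\|z^\eps-\sum_{j=0}^N\eps^jz_j\Big\|_{C^k(\mathbb R)}\leq C_{N,k}\,\eps^{N+1}.
\]
\end{theorem}

We measure the distance from a wave to the Stokes wave by
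\[
d=\|z-z_0\|_{C^1(\mathbb R)}+|\lambda-\lambda_0|+\eps .
\]
Let $\mathcal S_\delta$ be the set of waves with $\eps>0$ and $d<\delta$, with the topology of $C^1\times\mathbb R^2$. In $\mathcal S_\delta$ the speed may vary, and no bound is imposed on the curvature.

In Section \ref{sec:ripple} we assign to each wave in $\mathcal S_\delta$ a function $R:[0,\pi]\to\mathbb C$, which we call its \emph{ripple}. It is the deviation of the unit tangent $e^{i\theta}$ from an invariant slow manifold of \eqref{eq:ode}; see \eqref{eq:Rdef}.

\begin{theorem}[No continuous limit]\label{thm:index}
Let $(z_0,\lambda_0,0)$ be any Stokes wave. There are $\delta,C>0$ such that the following hold on $\mathcal S_\delta$.
\begin{enumerate}[label={\upshape(\roman*)}]
\item The ripple has the form $R(\alpha)=R(0)\exp(-i\int_0^\alpha\Lambda)$, with $|\eps\Lambda-q|\leq Cd$. The phase $\Theta=\Re\int_0^\pi\Lambda\,d\alpha$ is continuous on $\mathcal S_\delta$.
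\item We have $R(0)\sin\Theta\neq0$, and
\[
\eps\log|R(0)\sin\Theta|\to-\chi\qquad\text{as }d\to0 .
\]
\item The \emph{index} $n=\lfloor\Theta/\pi\rfloor$ is locally constant, and $|\eps n-\nu|\leq Cd$.
\end{enumerate}
Consequently $\eps$ is bounded away from zero on every connected subset of $\mathcal S_\delta$. No continuous path of waves with $\eps>0$ converges to the Stokes wave in $C^1\times\mathbb R^2$.
\end{theorem}

\begin{theorem}[Branches of ripples]\label{thm:branch}
Let the Stokes wave be nondegenerate. There is $\delta_1>0$ such that, for every sufficiently large $n$, the set $\mathcal S_\delta$ contains a compact connected set of waves with $\lambda=\lambda_0$ and index $n$. This set contains a wave with $\|z-z_0\|_{C^1}\leq C/n$ and a wave with $\|z-z_0\|_{C^1}=\delta_1$.
\end{theorem}

Informally, the expansion of a Stokes wave in powers of the surface tension is asymptotic to exact solutions at every small surface tension. However, every choice of these solutions must jump infinitely often. Each branch carries a fixed number of ripples, and when it approaches a resonance $\Theta\in\pi\mathbb Z$, the ripples grow instead of letting it pass.

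\begin{remark}
Theorem \ref{thm:exist}, Remark \ref{rem:BDT}, and a diagonal argument show that every wave on the Stokes branch is a limit of capillary-gravity waves as $\eps\to0$ through all values, if $\lambda$ is allowed to depend on $\eps$. The same holds, with uniform convergence, for any highest wave obtained as a uniform limit along the branch.
\end{remark}

\section{Existence for every small surface tension}\label{sec:existence}

In this section $\lambda=\lambda_0$ and the Stokes wave is nondegenerate. A family of numbers or functions is \emph{negligible} if it is $O(\eps^N)$ for every $N$, in every $C^k$ norm. We write $\simeq$ for equality up to a negligible term.

\subsection{Linearization and its approximate kernel}

Substituting $\sum\eps^ju_j$ into \eqref{eq:F} gives equations for $L_0u_j$ in terms of $u_0,\dots,u_{j-1}$, which have smooth even solutions. By Borel's lemma there is a function $U$, smooth in $(\alpha,\eps)$ and even in $\alpha$, with
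\[
U|_{\eps=0}=u_0,\qquad F(U,\eps)\simeq0 .
\]
To prove Theorem \ref{thm:exist} it suffices to find solutions $u\simeq U$.

Throughout this section $\tau$, $z'$, and $A$ are computed from $U$. Put
\[
Q=\tfrac12(Ae^\tau+e^{-\tau})=q+O(\eps),\qquad
P=\tfrac12(Ae^\tau-e^{-\tau})\simeq\eps|\partial|U .
\]
The linearization $L=D_uF(U,\eps)$ is
\[
Lv=\Re(T\HH v)+\left(Q-\tfrac12e^\tau\right)[v],\qquad
Th=i\eps h'-Qh-i\lambda e^\tau\partial^{-1}(z'h).
\]
The commutator of $\Pi_-$ with a smooth function is smoothing. Therefore
\begin{equation}\label{eq:smoothing}
T\HH v=\HH Lv+\mathcal Kv,\qquad \|\mathcal Kv\|_k\leq C_k\|v\|_{-1}\quad\text{for all }k,
\end{equation}
uniformly in $\eps$.

We next factor $T$. By power series and Borel's lemma, choose a function $j$, smooth in $(\alpha,\eps)$, such that
\[
Qj-\eps z'j^2-i\eps j'\simeq\lambda e^\tau,\qquad j(-\alpha)=\overline{j(\alpha)} .
\]
Set $p=Q-\eps z'j$ and $Jh=h+ij\,\partial^{-1}(z'h)$. If $h=\HH v$, then $[z'h]=0$, and a direct calculation gives
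\begin{equation}\label{eq:factor}
Th=(i\eps\partial-p)Jh+(\text{a negligible function})\cdot\partial^{-1}(z'h).
\end{equation}
By symmetry $[p]$ is real. Define
\begin{equation}\label{eq:omega}
\omega(\eps)=\frac{[p]}{\eps}=\frac\nu\eps+O(1).
\end{equation}
Choose $\mu$ with $|\mu|\leq\eps/2$ and $\omega-\mu/\eps\in\mathbb Z$; the resonances are the values of $\eps$ at which $\mu=0$. The function
\[
E(\alpha)=\exp\left(-\frac i\eps\int_0^\alpha(p-\mu)\right)
\]
is periodic, satisfies $E(-\alpha)=\overline{E(\alpha)}$, and obeys
\begin{equation}\label{eq:conj}
(i\eps\partial-p)(Ef)=E\,(i\eps\partial-\mu)f .
\end{equation}
Since $\Im p=O(\eps)$, both $|E|$ and $|E|^{-1}$ are bounded in every $C^k$.

Let $\OO_l$ be the class of families $E^lf$ with $f$ periodic and bounded in every $C^k$ as $\eps\to0$. Complex conjugation maps $\OO_l$ to $\OO_{-l}$. For $l\neq0$, repeated integration by parts shows that members of $\OO_l$ have negligible mean, and that $\partial^{-1}\OO_l\subset\eps\OO_l$. It also shows that, up to negligible terms, $\Pi_-$ is the identity on $\OO_l$ for $l>0$ and is zero for $l<0$.

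The $n$th term of the series $\sum(1-J)^nE$ lies in $\eps^n\OO_1$. Let $\widetilde E\in E+\eps\OO_1$ be an asymptotic sum with the same symmetry as $E$, so that $J\widetilde E\simeq E$. Define
\[
\varphi=\Re\widetilde E,\qquad\psi=\Re E,\qquad
\ell(f)=[E^{-1}\HH f],\qquad\ell_1(v)=[E^{-1}J\HH v].
\]
The functions $\varphi$ and $\psi$ are even, and the two functionals are real on $H^0_e$. We have
\begin{equation}\label{eq:kernel}
L\varphi\simeq-\mu\psi,\qquad\ell(\psi)\simeq1,\qquad\ell_1(\varphi)\simeq1 .
\end{equation}
Moreover $\ell(f)=2[E^{-1}f]$ up to a negligible multiple of $\|f\|$. In particular $|\ell(f)|\leq C\eps\|f\|_1$.

\begin{lemma}\label{lem:linear}
For all small $\eps$ and all $f\in H^0_e$, there is a unique $(r,b)\in H^1_e\times\mathbb R$ with
\[
Lr-b\psi=f,\qquad\ell_1(r)=0 .
\]
It satisfies
\[
\eps^2\|r\|_1+\eps\|r\|+\|r\|_{-1}+|b|\leq C\|f\|,
\]
and $|b+\ell(f)|$ is at most a negligible multiple of $\|f\|$.
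\end{lemma}

\begin{proof}
The map $(r,b)\mapsto(Lr-b\psi,\ell_1(r))$ is Fredholm of index zero, so it suffices to prove the estimates. Write $J\HH r=Ey$; then $[y]=0$. By \eqref{eq:smoothing}, \eqref{eq:factor}, and \eqref{eq:conj},
\[
(i\eps\partial-\mu)y=E^{-1}\left(\HH f+b\HH\psi+\mathcal Kr\right),
\]
up to an error whose $L^2$ norm is a negligible multiple of $\|r\|_{-1}$. Taking means shows that $|b+\ell(f)|$ is at most a negligible multiple of $|b|+\|r\|_{-1}$.

For $k\neq0$ we have $|\eps k+\mu|\geq\eps|k|/2$. One integration by parts gives $\|E^{-1}\mathcal Kr\|_{-1}\leq C\eps\|r\|_{-1}$. Hence
\[
\|r\|\leq C\left(\|y\|+\|r\|_{-1}\right)\leq\frac C\eps\left(\|f\|+|b|\right)+C\|r\|_{-1}.
\]
On the other hand, $L_0$ is invertible on $H^{-1}_e$ and $\|(L-L_0)r\|_{-1}\leq C\eps\|r\|$. Therefore
\[
\|r\|_{-1}\leq C\left(\|f\|+|b|+\eps\|r\|\right).
\]
For small $\eps$ these three bounds give $\eps\|r\|+\|r\|_{-1}+|b|\leq C\|f\|$. The bound on $\|r\|_1$ follows from the equation, because $L-\eps|\partial|$ is bounded on $L^2$.
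\end{proof}

\subsection{Lyapunov--Schmidt reduction}

For a given ripple amplitude $a$, we solve
\begin{equation}\label{eq:LS}
F(U+a\varphi+r,\eps)=b\psi,\qquad\ell_1(r)=0
\end{equation}
for $(r,b)$. The nonlinear part of $F$ is analytic and uniformly bounded on a fixed ball of the complexification of $H^1_e$. The inverse in Lemma \ref{lem:linear} has norm $O(\eps^{-2})$, and $\|\varphi\|_1=O(\eps^{-1})$. The term $aL\varphi\simeq-a\mu\psi$ can be absorbed into $b\psi$.

For complex $|a|\leq\eps^4$, the contraction mapping theorem therefore gives a unique solution with $\|r\|_1\leq\eps^3$. The functions $r(a)$ and $b(a)$ are analytic, uniformly bounded, and real for real $a$. The value $r(0)$ is negligible in $H^1$. Each real zero of $b$ gives a wave.

\subsection{Solving the reduced equation}

\begin{lemma}\label{lem:cubic}
There is a negligible $\eta>0$ such that, for $|a|\leq\eps^4/2$,
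\[
b(a)=-\mu a+b_3a^3+O\left(\eta+\eps^{-16}|a|^4\right),\qquad
b_3=-\tfrac18\left[q|E|^2\right]+O(\eps).
\]
\end{lemma}

\begin{proof}
Subtract the negligible term $F(U,\eps)+a(L\varphi+\mu\psi)$ from the left side of \eqref{eq:LS}. This changes $b(a)$ by a negligible amount. For the modified equation,
\[
r=a^2r_2+a^3r_3+\cdots,\qquad b=-\mu a+b_2a^2+b_3a^3+\cdots,
\]
and Cauchy's estimates bound the terms of $b$ beyond the cubic by $C\eps^{-16}|a|^4$. Let $F_2$ and $F_3$ be the quadratic and cubic parts of $F$ at $U$, with $F_2$ written as a symmetric bilinear map. Then
\[
Lr_2-b_2\psi=-F_2(\varphi,\varphi),\qquad
Lr_3-b_3\psi=-2F_2(\varphi,r_2)-F_3(\varphi).
\]

A perturbation $v$ of $U$ changes $\tau$ by $t=v-[v]$ and changes $A$ by $\sum_{n\geq1}B_n(v)$, where
\[
B_1=[v]-2\lambda\,\partial^{-1}\Im(z'\HH v),\qquad
B_n=-\frac{2\lambda}{n!}\,\partial^{-1}\Im\left(z'(\HH v)^n\right)\quad(n\geq2).
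\]
Consequently
\begin{align*}
-F_2(v,v)&=\tfrac12Pt^2+\tfrac12e^\tau(B_1t+B_2),\\
-F_3(v)&=\tfrac16Qt^3+\tfrac12e^\tau\left(\tfrac12B_1t^2+B_2t+B_3\right).
\end{align*}
We have $P\in\eps\OO_0$ and $B_n(\varphi)\in\eps(\OO_n+\OO_{-n})$. Thus $F_2(\varphi,\varphi)\in\eps(\OO_2+\OO_0+\OO_{-2})$. It has no component in $\OO_1$, so its image under $\ell$ is negligible. By Lemma \ref{lem:linear},
\[
b_2\simeq0,\qquad\|r_2\|\leq C,\qquad\|r_2\|_{-1}\leq C\eps .
\]

In $F_2(\varphi,r_2)$, the terms containing $P$, $B_1(\varphi)$, or $B_1(r_2)$ are $O(\eps)$ in $L^2$. The remaining term comes from $B_2$ and is bounded in $H^1$. Hence $\ell(F_2(\varphi,r_2))=O(\eps)$. Finally $F_3(\varphi)=-\frac16q\psi^3+O(\eps)$, and the $\OO_1$ component of $\psi^3$ is $\frac38|E|^2E$. This gives the formula for $b_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
The coefficient $b_3$ is bounded away from zero. Put $a_*=\eta^{1/4}$, which is negligible. For $|a|\leq2a_*$ the error in Lemma \ref{lem:cubic} is $o(a_*^3)$. Whatever the value of $\mu$, at least one of the numbers $|\mu-b_3a_*^2|$ and $|\mu-4b_3a_*^2|$ exceeds $|b_3|a_*^2$. So $b$ has opposite signs at $\pm a_*$ or at $\pm2a_*$, and it has a zero with $|a|\leq2a_*$.

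The corresponding $v=a\varphi+r(a)$ is negligible in $H^1$. It satisfies
\begin{equation}\label{eq:bootstrap}
\eps|\partial|v\simeq F(U,0)-F(U+v,0),
\end{equation}
so by induction it is negligible in every $H^k$. The resulting map $z$ is injective because $\Re z'>0$.
\end{proof}

\subsection{Additional remarks}

Next to each resonance there is a value of $\eps$ with $\mu=-\eps^{34}$. At this value,
\[
b(\eps^{17}x)=\eps^{51}\left(x-|b_3|x^3+O(\eps)\right)
\]
for bounded $x$. Hence there are at least three distinct waves near the Stokes wave with the same speed, period, and surface tension. The outer two carry ripples of opposite sign. They are the analogues, on a wave of finite amplitude, of the pair of Wilton ripples computed in \cite{AAS}.

\section{Ripple asymptotics}\label{sec:ripple}

We now prove Theorem \ref{thm:index}. The Stokes wave may be degenerate. The coefficient $m$ and the parameters $\lambda,\eps$ in \eqref{eq:ode} are those of a wave with $\eps>0$ and small $d$. By the maximum principle, $|m-m_0|\leq d$ on the closed upper half-plane.

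\subsection{An invariant slow manifold}

Set
\[
\Sigma=\{0\leq\alpha\leq\pi,\ 0\leq\beta\leq\beta_0+1\}\setminus\{i\beta:\beta\geq\beta_0\},
\qquad w_*=\pi+i(\beta_0+2).
\]
For small $\zeta\in\mathbb C$, let $(\Phi_0,A_0)(w;\zeta)$ solve \eqref{eq:reduced} with $A_0(w_*;\zeta)=A_0(w_*)+\zeta$. Let $(\Phi,A)(w;\zeta)$ solve \eqref{eq:ode} with the same initial values at $w_*$. Both solutions are continued along straight segments from $w_*$.

\begin{lemma}\label{lem:outer}
Let $K\subset\Sigma$ be compact. If $|\zeta|$ and $d$ are sufficiently small, then both solutions exist on a fixed neighborhood of $K$ in the closed upper half-plane, and there
\[
|\Phi(w;\zeta)-\Phi_0(w;\zeta)|+|A(w;\zeta)-A_0(w;\zeta)|\leq C_Kd .
\]
They are holomorphic in $\zeta$, and in $w$ for $\beta>0$. They also solve their equations along the real axis.
\end{lemma}

\begin{proof}
A segment from $w_*$ to a point of $K$ has direction $-(e_1+ie_2)$ with $e_1\geq0$ and $e_2\geq c>0$. By Lemma \ref{lem:stokes}, on this segment
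\[
\Re\left(iq\,(e_1+ie_2)\right)=-e_1\Im q-e_2\Re q\leq-c_K<0 .
\]
This persists on nearby segments, and with $q$ replaced by $\sqrt{A_0(w;\zeta)}$. The differences $X=\Phi-\Phi_0$ and $Y=A-A_0$ vanish at $w_*$. While they are small,
\[
i\eps X'=\sqrt{A_0}\,X+O\left(|X|^2+|Y|+d\right),\qquad Y'=O(|X|+d).
\]
If $t$ is arclength, the first equation gives $\eps\,\partial_t|X|\leq-c|X|+C(|Y|+d)$. Thus $|X(t)|\leq C(d+\sup_{[0,t]}|Y|)$, and Gronwall's inequality for $Y$ proves the estimate. Continuation along rays from one point defines a holomorphic function. The equations hold on $\beta=0$ by passing to the limit in their integrated form.
\end{proof}

Apply the lemma with $K_0=\{0\leq\alpha\leq\pi,\ 0\leq\beta\leq\beta_0/2\}$. The derivative $\partial_\zeta A_0(w;0)$ solves a scalar linear equation and does not vanish. By Cauchy's estimates, for small $d$ the map $\zeta\mapsto A(w;\zeta)$ is injective on a fixed disc about $0$, and its image contains a fixed disc about $A_0(w)$. On the latter disc we define $W(w,\cdot)$ by
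\[
W\big(w,A(w;\zeta)\big)=\Phi(w;\zeta).
\]
The graph $\Phi=W(w,A)$ is invariant under \eqref{eq:ode}, which means that
\begin{equation}\label{eq:invariance}
2i\eps\left(W_w+i\lambda m(W^2-1)W_A\right)=AmW^2-\frac1m .
\end{equation}
After shrinking the disc, we have
\begin{equation}\label{eq:West}
W=\frac1{m_0\sqrt A}+O(d),\qquad W_A=-\frac1{2m_0A^{3/2}}+O(d).
\end{equation}
Since $w_*$ lies on the line $\alpha=\pi$, where the system is real, $W(\pi,A)$ is real for real $A$. For $\eps>0$, the functions $W$ and $W_A$ depend continuously on $(m,\lambda,\eps)$, with $m$ measured in the supremum norm.

We define the ripple of the wave $(\Phi(\alpha),A(\alpha))$ by
\begin{equation}\label{eq:Rdef}
R(\alpha)=\Phi(\alpha)-W(\alpha,A(\alpha)),\qquad0\leq\alpha\leq\pi .
\end{equation}
Subtracting \eqref{eq:invariance} from \eqref{eq:ode} gives the exact equation
\begin{equation}\label{eq:Req}
R'=-i\Lambda R,\qquad\Lambda=m\,(\Phi+W)\left(\frac A{2\eps}+\lambda W_A\right).
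\end{equation}

The manifold is real at the trough. The essential fact is that it is not real at the crest.

\begin{proposition}\label{prop:split}
For small $d$ we have $\Im W(0,A(0))\neq0$. Moreover,
\[
\eps\log|\Im W(0,A(0))|\to-\chi\qquad\text{as }d\to0 .
\]
\end{proposition}

We prove this in the next two subsections.

\subsection{The inner equation}

Near $i\beta_0$ the system will reduce to the following equation, which contains no parameters:
\begin{equation}\label{eq:inner}
5\frac{d\gamma}{ds}=\gamma^2(1-\gamma^2)-\frac\gamma s .
\end{equation}

\begin{lemma}\label{lem:inner}
Let $\gamma$ be continuous on $\{\Im s\geq0,\ |s|\geq\rho_0\}$ and a holomorphic solution of \eqref{eq:inner} in the interior. Suppose that $\gamma\to1$ uniformly as $|s|\to\infty$. Then $\gamma(\rho_0)$ is not real.
\end{lemma}

\begin{proof}
On the negative real axis, $\Im\gamma$ solves a scalar linear equation whose coefficient tends to $-2/5$. It is bounded as $s\to-\infty$, so it vanishes identically. Suppose that $\gamma(\rho_0)$ is real. Then $\gamma$ is real on the positive axis too. By reflection it is holomorphic and bounded near infinity, and so $f=1/\gamma$ has a convergent expansion $\sum f_ns^{-n}$ with $f_0=1$.

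In terms of $f$, equation \eqref{eq:inner} is $f^{-2}=1-f/s+5f'$, that is,
\[
f=\Big(1-\sum_{n\geq0}(5n+1)f_ns^{-n-1}\Big)^{-1/2}.
\]
The Taylor coefficients of $(1-x)^{-1/2}$ are positive. By induction $f_n>0$ and $f_{n+1}\geq\frac12(5n+1)f_n$. The series therefore diverges for every $s$, which is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:split}}

In this proof $(\Phi,A)$ denotes the solution $(\Phi,A)(\cdot\,;\zeta)$ whose second component at $w=0$ equals that of the wave. Then $\zeta=O(d)$, the value $A(0)$ is real, and we must estimate $\Im\Phi(0)$.

\smallskip
\emph{Step 1: Change of variables.} Near $i\beta_0$ we use $A$ as the independent variable. Put
\[
G=\frac1{m\Phi},\qquad M=\frac m{\lambda(1-m^2G^2)} .
\]
Then \eqref{eq:ode} becomes
\begin{equation}\label{eq:Asys}
\frac{dw}{dA}=-iMG^2,\qquad
\frac{dG}{dA}=MG^2\left(\frac{A-G^2}{2\eps}+\frac{im'}mG\right).
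\end{equation}
Near $i\beta_0$, all derivatives of $m-m_0$ are $O(d)$ by Cauchy's estimates. With $s=M_0A^{5/2}/\eps$ and $\gamma=G/\sqrt A$, the second equation is
\begin{equation}\label{eq:gamma}
5\frac{d\gamma}{ds}=\frac M{M_0}\gamma^2(1-\gamma^2)-\frac\gamma s\left(1-2iM\frac{m'}mA^2\gamma^2\right).
\end{equation}

Fix a small $A_1>0$. Let $\rho=M_0A_1^{5/2}/\eps$, and let $\mathcal T$ be the closed triangle with vertices $s_*=(-2+i)\rho$, $-\rho$, and $\rho$. In the $A$ plane, $\mathcal T$ corresponds to a fixed set with $|A|\leq2A_1$ and $0\leq\arg A\leq2\pi/5$.

By Lemma \ref{lem:stokes}, $w^0$ maps the arc corresponding to the side $[s_*,\rho]$ to a compact arc in $\Sigma$, on which $A_0'\neq0$. By Lemma \ref{lem:outer} we may invert $A(w)$ near this arc. This gives a solution of \eqref{eq:Asys} along $[s_*,\rho]$, with $\gamma\to1$ and $w\to w^0$ there as $d\to0$.

\smallskip
\emph{Step 2: Continuation to the inner region.} We continue this solution along the segments from $s_*$ to the points $s\in\mathcal T$ with $|s|\geq\rho_0$, where $\rho_0$ is a large constant. The direction of such a segment has argument in $[-\pi/4,0]$. Every point on it has modulus at least $|s|/5$, since the angle between $s$ and $s_*$ is at most $\pi-\arctan\frac12$. Its image in the $A$ plane has length $O(A_1)$.

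While $|\gamma-1|$ is below a small absolute constant, the first equation in \eqref{eq:Asys} gives $|w-i\beta_0|\leq CA_1^2+o(1)$. So $M/M_0$ is close to $1$, and \eqref{eq:gamma} gives
\[
\partial_t|\gamma-1|\leq-\tfrac15|\gamma-1|+\frac C{|s|}
\]
along the segment ending at $s$, where $t$ is arclength. Take $A_1$ small, $\rho_0$ large, and then $d$ small. A continuity argument shows that the solution exists on $\mathcal T\cap\{|s|\geq\rho_0\}$, with
\[
|\gamma(s)-1|\leq|\gamma(s_*)-1|+\frac C{|s|}.
\]
It follows that $G^2-A\to0$ uniformly along all these segments as $d\to0$. By Gronwall's inequality, $w-w^0\to0$ uniformly as well. In particular $M\to M_0$ on bounded sets in the $s$ plane.

By the Arzel\`a--Ascoli theorem, every sequence with $d\to0$ has a subsequence along which $\gamma$ converges locally uniformly to a function satisfying the hypotheses of Lemma \ref{lem:inner}. Hence $|\Im\gamma(\rho_0)|\geq c>0$ for all small $d$. At the point $A_2=(\rho_0\eps/M_0)^{2/5}$, this says that
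\begin{equation}\label{eq:innerlower}
|\Im G(A_2)|\geq c\,\eps^{1/5}.
\end{equation}

\smallskip
\emph{Step 3: Leaving the inner region.} For real $A\in[A_2,A_1]$, the pair $(-\bar w,\bar G)$ also solves \eqref{eq:Asys}. Both solutions lie in the convex region where $w$ is near $i\beta_0$ and $|G|\leq2\sqrt A$. There the right side of \eqref{eq:Asys} has Lipschitz constant at most $C_0(1+A^{3/2}/\eps)$, with $C_0$ independent of $A_1$. Gronwall's inequality and \eqref{eq:innerlower} give
\[
|\Re w(A_1)|+|\Im G(A_1)|\geq c\,\eps^{1/5}\exp\left(-C_0A_1^{5/2}/\eps\right).
\]

Let $\beta_1=\Im w(A_1)$. On the imaginary axis, write $X(\beta)=\Im\Phi(i\beta)$ and $Y(\beta)=\Im A(i\beta)$. Near $w^0(A_1)$ the functions $\Phi(w)$ and $A(w)$ converge to $\Phi_0$ and $A_0$ together with their derivatives, and $A_0'(w^0(A_1))$ is imaginary and nonzero. Since $A$ is real at $w(A_1)$, it follows that $|\Re w(A_1)|\leq C|Y(\beta_1)|$. Since $m$ is real on the axis, we then have $|\Im G(A_1)|\leq C(|X|+|Y|)(\beta_1)$. Therefore
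\begin{equation}\label{eq:mid}
c\,\eps^{1/5}\exp\left(-C_0A_1^{5/2}/\eps\right)\leq|X(\beta_1)|+|Y(\beta_1)|\leq C .
\end{equation}

\smallskip
\emph{Step 4: Descent to the crest.} On $[0,\beta_1]$, take imaginary parts in \eqref{eq:ode} and use Lemma \ref{lem:outer}. This gives the real linear system
\[
\eps\,\partial_\beta X=(q+O(d))X+O(1)Y,\qquad\partial_\beta Y=O(1)X,\qquad Y(0)=0 .
\]
If $X(0)=0$, then $X$ and $Y$ vanish identically, contrary to \eqref{eq:mid}. So $X(0)\neq0$. The ratio $Y/X$ starts at zero and satisfies
\[
\eps\,\partial_\beta(Y/X)=O(\eps)-(q+O(d))\,Y/X+O\left((Y/X)^2\right).
\]
As $q$ has a positive lower bound on $[0,\beta_1]$, the ratio remains $O(\eps)$. Consequently
\[
\eps\log\left|\frac{X(\beta_1)}{X(0)}\right|=\int_0^{\beta_1}q(i\beta)\,d\beta+O(d).
\]
Combine this with \eqref{eq:mid}, let $d\to0$, and then let $A_1\to0$. We obtain $\eps\log|X(0)|\to-\chi$. \qed

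\subsection{Proof of Theorem \ref{thm:index}}

Part (i) follows from \eqref{eq:West} and \eqref{eq:Req}, since $A_0m_0\Phi_0=q$ and $\eps\leq d$.

By symmetry the wave has $\Phi(0)=\Phi(\pi)=1$. Hence $R(\pi)$ is real, while $\Im R(0)=-\Im W(0,A(0))$. Since $R(0)=R(\pi)\exp(i\int_0^\pi\Lambda)$, we obtain
\[
|R(0)\sin\Theta|=|\Im W(0,A(0))| .
\]
Proposition \ref{prop:split} now gives (ii).

In particular the continuous function $\Theta$ never lies in $\pi\mathbb Z$, so the index is locally constant. The bound in (iii) follows from (i). We may assume $C\delta<\nu/2$; then $\eps\geq\nu/(2n)$ on any connected set of index $n$. Finally, a path converging to the Stokes wave would have a connected tail in $\mathcal S_\delta$ on which $\eps\to0$, and this is impossible. \qed

\section{Branches of ripples}\label{sec:branches}

We again assume that $\lambda=\lambda_0$ and that the Stokes wave is nondegenerate. The next lemma connects the two constructions. Recall $\omega$ from \eqref{eq:omega}.

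\begin{lemma}\label{lem:link}
\begin{enumerate}[label={\upshape(\roman*)}]
\item For any family of waves with $u\simeq U$, we have $\Theta=\pi\omega(\eps)+o(1)$ as $\eps\to0$.
\item There is $\delta_2>0$ such that the waves in $\mathcal S_{\delta_2}$ with $\lambda=\lambda_0$ and $|\sin\Theta|=1$ satisfy $u\simeq U$, uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Here $d=O(\eps)$, and $m\to m_0$ in $C^1$ on the closed upper half-plane. In the proof of Lemma \ref{lem:outer} we then have $X=O(\eps)$ and $X'=O(1)$. Differentiating the first equations in \eqref{eq:ode} and \eqref{eq:reduced} gives $i\eps X''=\sqrt{A_0}\,X'+o(1)$. The decay along the segments shows that $X'\to0$ on $[0,\pi]$.

At a point $\alpha$, compare the wave with the solution $\Phi(\cdot\,;\zeta)$ which has the same value of $A$ there. Both derivatives $\Phi'$ tend to $\Phi_0'$. So \eqref{eq:ode} gives $Am(\Phi^2-W^2)=o(\eps)$, that is, $R=o(\eps)$. From \eqref{eq:West} and \eqref{eq:Req},
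\[
\Lambda=\frac{Ae^\tau}\eps-\frac{\lambda z_0'}{A_0}+o(1)=\frac{p+P}\eps+o(1).
\]
In the last step we used $Ae^\tau\simeq Q+P$ and $j=\lambda/A_0+O(\eps)$. Since $P$ is even and $[P]\simeq0$, integration over $[0,\pi]$ proves (i).

(ii) By Theorem \ref{thm:index}, if $\delta_2$ is small then $|R|\leq e^{-\chi/(2\eps)}$ on $[0,\pi]$. Picard iteration in half-discs continues the wave holomorphically into $\beta>0$ as a solution of \eqref{eq:ode}. Equation \eqref{eq:Req} remains valid, with $|\Lambda|\leq C/\eps$, while $(\Phi,A)$ stays near $(\Phi_0,A_0)$. Hence $R$ remains exponentially small up to a fixed height $\beta_2>0$. By \eqref{eq:West} and Gronwall's inequality for $A$, the solution stays within $O(d)$ of $(\Phi_0,A_0)$ up to that height.

Thus $z'=m\Phi^2$ extends, by reflection in $\alpha=0$ and $\alpha=\pi$, to the half-plane $\beta<\beta_2$, with $z'-z_0'=O(d)$. It follows that $v=u-U$ satisfies $\|v\|_k\leq C_kd$ for every $k$. Now use \eqref{eq:bootstrap}, the invertibility of $L_0$ on $H^1_e$, and interpolation. Up to negligible terms,
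\[
\|v\|_1\leq C\eps\|v\|_2\leq C_k\,\eps\,\|v\|_1^{1-1/k}.
\]
Therefore $\|v\|_1=O(\eps^k)$ for every $k$, and interpolation gives the same in all higher norms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:branch}]
The function $\omega$ is strictly decreasing for small $\eps$. Let $I_n$ be the interval on which $n+\frac14\leq\omega\leq n+\frac34$. On $I_n$ we have $|\mu|\geq\eps/4$. Writing $v=a\varphi+r$ with $\ell_1(r)=0$, and using \eqref{eq:kernel} and Lemma \ref{lem:linear}, we find that
\[
\|v\|_1\leq C\eps^{-2}\|Lv\| .
\]
For $\eps\in I_n$ there is therefore exactly one solution with $\|u-U\|_1\leq\eps^3$. It is the solution of Theorem \ref{thm:exist}, it depends continuously on $\eps$, and $D_uF$ is invertible there. Call this arc of solutions $\mathcal A_n$. By Lemma \ref{lem:link}(i), for large $n$ its waves have index $n$, and $\Theta-(n+\frac12)\pi$ has opposite signs at its two ends. On $\mathcal A_n$ we have $\|z-z_0\|_{C^1}\leq C/n$.

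Fix $\delta_1<\frac12\min(\delta,\delta_2)$. Let $Z_n$ be the set of waves of index $n$ with $\lambda=\lambda_0$, $\|z-z_0\|_{C^1}\leq\delta_1$, and $0<\eps\leq\delta_1$. On $Z_n$ we have $\nu/(2n)\leq\eps\leq2\nu/n$. By \eqref{eq:F}, $Z_n$ is bounded in $H^2_e\times\mathbb R$, and so it is compact in $H^1_e\times\mathbb R$. By both parts of Lemma \ref{lem:link}, for large $n$ every wave in $Z_n$ with $\Theta=(n+\frac12)\pi$ lies in the interior of $\mathcal A_n$.

Suppose that the component of $Z_n$ containing $\mathcal A_n$ has no wave with $\|z-z_0\|_{C^1}=\delta_1$. The usual separation argument \cite{Rabinowitz} gives a bounded open neighborhood $\mathcal U\subset H^1_e\times(\nu/(4n),\delta_1)$ of this component, such that $\partial\mathcal U$ contains no solutions and every solution in $\mathcal U$ belongs to $Z_n$. Extend $\Theta$ from these solutions to a bounded continuous function on $\overline{\mathcal U}$. The map
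\[
(u,\eps)\mapsto\left((1+\eps|\partial|)^{-1}F(u,\eps),\ \Theta-t\right)
\]
is of the form identity plus compact. Its Leray--Schauder degree on $\mathcal U$ does not depend on $t\in\mathbb R$.

For $t=n\pi$ there are no zeros, by Theorem \ref{thm:index}, so the degree is $0$. For $t=(n+\frac12)\pi$ all zeros lie on $\mathcal A_n$. Along this arc $D_uF$ is invertible and $\Theta-t$ changes sign, so the product formula gives degree $\pm1$. This contradiction completes the proof.
\end{proof}

\section{Conclusion}

We have described the limit of vanishing surface tension for symmetric periodic waves on deep water, near a Stokes wave of any amplitude below the highest. A nondegenerate Stokes wave persists for every small surface tension, but no Stokes wave persists continuously. The nearby capillary-gravity waves are separated according to their number of ripples by an exponentially small effect, whose presence follows from the divergence of a single series with positive coefficients.

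Our results do not address paths through asymmetric waves, and we have not followed the branches of Theorem \ref{thm:branch} beyond a fixed $C^1$ neighborhood of the Stokes wave. We have determined the exponent of the ripple amplitude, but not the algebraic prefactor predicted in \cite{ST}. The corresponding limit of vanishing bending stiffness for the interfacial waves of \cite{AAS} leads to an inner equation of higher order, and is not treated here.

\end{document}
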